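\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\VV{{\mathbb V}}
\newcommand\calO{{\mathcal O}}
\newcommand\calB{{\mathcal B}}
\newcommand\calC{{\mathcal C}}
\newcommand\calE{{\mathcal E}}
\newcommand\F{{\mathcal F}}
\newcommand\K{{\mathcal K}}
\newcommand\calL{{\mathcal L}}
\newcommand\M{{\mathcal M}}
\newcommand\calP{{\mathcal P}}
\newcommand\calQ{{\mathcal Q}}
\newcommand\T{{\mathcal T}}
\newcommand\calV{{\mathcal V}}
\newcommand\sH{{\mathsf H}}
\newcommand\sS{{\mathsf S}}
\newcommand\sT{{\mathsf T}}
\newcommand\sX{{\mathsf X}}
\newcommand\se{{\mathsf e}}
\newcommand\ee{{\mathbf e}}
\newcommand\eps{\varepsilon}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\gr{\operatorname{gr}}
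\newcommand\At{\mathrm{At}}
\newcommand\Coh{\mathrm{Coh}}
\newcommand\Reg{\mathrm{Reg}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Integral Representation of Solutions\\ of the\\
Elliptic Knizhnik-Zamolodchikov Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Knizhnik-Zamolodchikov equations of the Baxter-Belavin elliptic $r$
matrix are solved by explicit period integrals of a complex power of a
resultant. At every irrational level these integrals yield all solutions,
for every $sl_N$ and arbitrary finite dimensional modules. At rational
levels the same integrals with logarithms suffice, and the flat connection
of the twisted WZW model is of geometric origin.
\end{abstract}

\section{Introduction}

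Every classical $r$ matrix in the list of Belavin and Drinfeld \cite{BD}
defines a system of Knizhnik-Zamolodchikov (KZ) equations. In the rational
case the solutions are hypergeometric integrals \cite{SV}, and the same is
true in the trigonometric case \cite{Ch1}.

For the elliptic $r$ matrix, Etingof \cite{Et1} wrote solutions as twisted
traces of vertex operators and computed their monodromy. He pointed out
that no integral formula was known. Kuroki and Takebe \cite{KT} identified
the system with the flat connection of the twisted Wess-Zumino-Witten (WZW)
model. Takebe \cite{Ta} then studied the trigonometric degeneration of this
model, and named the integral representation as a goal of that study.

The usual methods lead to a different system. The integrals of Felder and
Varchenko \cite{FV} solve the KZ-Bernard equations, which contain a
dynamical variable. For $N=2$, Babujian, Lima-Santos and Poghossian
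\cite{BLP} found that the off-shell Bethe ansatz does not solve the elliptic
KZ equations themselves, but a modification which is gauge equivalent to
the KZ-Bernard equations. As far as we know, Etingof's problem has remained
open.

In this paper we solve it. Let $\kappa$ be the shifted level. For $n>N$
copies of the vector representation of $sl_N$ and $z_1+\dots+z_n=0$, the
answer is
\begin{multline}
 \langle w(z_1-x)\otimes\dots\otimes w(z_n-x),\Psi(z)\rangle\\
 =\prod_{i<j}\theta(z_i-z_j)^{(N-1)/N\kappa}
 \int_\Gamma R(\varphi)^{-1/\kappa}\,\bar\varphi_1(x)\,\omega .
 \label{intro}
\end{multline}
The integration variable $\varphi$ is an $N\times N$ matrix of theta
functions whose determinant is $\prod_i\theta(\,\cdot-z_i)$. The polynomial
$R$ is the resultant of its first $N-1$ columns, $\bar\varphi_1$ stands for
certain entries of its first column, and $\omega$ is a natural volume form.
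The covector $w$ consists of theta functions, and the solution $\Psi$ is
recovered from the left hand side by a differential operator. We prove that
\eqref{intro} gives all solutions whenever $\kappa\notin\Q$. Arbitrary
finite dimensional modules require one more contour integral. For rational
$\kappa$ we deduce that the monodromy is of geometric origin. The
identification with a Gauss-Manin connection holds for all the elliptic $r$
matrices of \cite{BD}; the closed formula \eqref{intro} is for the one used
in \cite{Ta}.

The proof runs the construction of automorphic sheaves of Drinfeld
\cite{Dr} and Laumon \cite{La} backwards, with a twist by a complex power of
the determinant bundle. We start from a twisted $D$-module supported on
indecomposable vector bundles, an elliptic form of Lusztig's cuspidal sheaf
\cite{Lu}. After $N-1$ Radon transforms it becomes a module over the
Cherednik algebra of the curve, by the Hamiltonian reduction of
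\cite{GG,FG}. The key observation is that the transforms preserve global
sections. Finiteness of these sections forces the module to have the same
singularities as the KZ connection, and a rigidity theorem identifies the
two.

Several earlier ideas guided this argument. Cuspidal $D$-modules were linked
to finite dimensional modules of Cherednik algebras in \cite{CEE,FG}.
Explicit local systems were extracted from rigid automorphic sheaves in
\cite{HNY}. A relation between twisted Whittaker coefficients and conformal
blocks is predicted by quantum Langlands duality \cite{Ga}; we do not use
that duality, whose unramified form at irrational level has been announced
in \cite{OA}. The scalar reduction on the left of \eqref{intro} is an
elliptic analogue of the maps of Matsuo \cite{Ma} and Cherednik \cite{Ch2}.

The plan is as follows. We recall the elliptic KZ equations in
\S\ref{sec:review}. The integrals are defined and the main theorem is stated
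in \S\ref{sec:integrals}. The rigidity theorem is proved in
\S\ref{sec:rigidity} and the main theorem in \S\ref{sec:int1}. General
modules and rational levels are treated in \S\ref{sec:int2}. We work out the
smallest cases in \S\ref{sec:example} and list remaining problems in
\S\ref{sec:summary}.

\subsection*{Notations}

\begin{itemize}
\item $N\geqq2$, $d$, $n$: integers with $0<d<N$, $\gcd(d,N)=1$ and $n>N$.
 We put $\delta=\gcd(n,N)$.
\item $\kappa\neq0$: the level plus $N$. We put $c=1/\kappa$. The word
 ``irrational'' means $c\in\C\smallsetminus\Q$.
\item $\ee(x)=\exp(2\pi ix)$ and $\eps=\ee(1/N)$.
\item $X=\C/(\Z+\tau\Z)$. Its $n$-th symmetric power is $X^{(n)}$, the
 translation by $x$ is $t_x$, and $\sigma_{ij}\in S_n$ is a transposition.
\item $\theta$: the odd theta function, with $\theta(x+1)=-\theta(x)$ and
 $\theta(x+\tau)=-\ee(-x-\tau/2)\theta(x)$. We put
 \[
  \Theta_z(x)=\prod_{i=1}^n\theta(x-z_i),\qquad
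  \Delta(z)=\prod_{i<j}\theta(z_i-z_j).
 \]
\item $\calL=\calO_X(n[0])$. Its sections are functions with the
 quasi-periodicity of $\theta^n$. If $\sum z_i=0$, then
 $\Theta_z\in H^0(\calL)$.
\end{itemize}

\section{Review of the elliptic KZ equations}
\label{sec:review}

Let $e_a$ ($a\in\Z/N\Z$) be the standard basis of $\C^N$. As in \cite{Ta},
put $\beta e_a=e_{a-1}$ and $\gamma e_a=\eps^{-a}e_a$. The elliptic $r$
matrix is the unique $sl_N\otimes sl_N$-valued meromorphic function with
\[
 r(x+1)=(\Ad\gamma^d\otimes1)\,r(x),\qquad
 r(x+\tau)=(\Ad\beta\otimes1)\,r(x),
\]
whose poles are simple and lie on the lattice, with residue
$\sigma_{12}-1/N$ at $0$. The twisted WZW model of \cite{Ta} has $d=1$.

Let $V_1,\dots,V_L$ be finite dimensional $sl_N$-modules. The {\em elliptic
KZ equations} for a function $\Psi$ with values in
$V_1\otimes\dots\otimes V_L$ are
\begin{equation}
 \kappa\,\frac{\partial\Psi}{\partial z_i}
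 =\sum_{j\neq i}r_{ij}(z_i-z_j)\,\Psi,\qquad i=1,\dots,L.
 \label{KZ}
\end{equation}
They define an algebraic flat connection on an open subset of
$(\C/(N\Z+N\tau\Z))^L$, and their solutions are invariant under simultaneous
translation of the $z_i$. Until \S\ref{sec:int2} we take $L=n$ and
$V_i=\C^N$.

Let $\calE$ be the stable bundle of rank $N$ and degree $d$ whose sections
are row vectors with
\[
 f(x+1)=-f(x)\gamma^{-d},\qquad
 f(x+\tau)=-\ee\bigl(-\tfrac dN(x+\tfrac\tau2)\bigr)f(x)\beta^{-1}.
\]
When $d=1$, we have $\det\calE=\calO_X([0])$, and $H^0(\calE)$ is spanned by
the row vector $w$ with components
\begin{equation}
 w_a(x)=\sum_{k\in a+N/2+N\Z}
 \ee\Bigl(\frac{k^2\tau}{2N}+\frac{kx}N+\frac k2\Bigr).
 \label{def:w}
\end{equation}
On $\K=\calE^{\boxtimes n}$ we introduce the connection
\[
 \nabla_if=\partial_if+c\sum_{j\ne i}f\,r_{ij}(z_i-z_j)
 -\frac dN\,\frac{\theta'(z_i)}{\theta(z_i)}\,f .
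\]
Its {\em solutions}, that is, its local horizontal maps to the sheaf of
holomorphic functions, are the maps
\begin{equation}
 f\longmapsto\prod_i\theta(z_i)^{-d/N}\langle f,\Psi\rangle,
 \label{solK}
\end{equation}
where $\Psi$ satisfies \eqref{KZ}. We single out the local properties of
$\K$.

\begin{definition}
A {\em connection of KZ type} is a non-zero $S_n$-equivariant torsion free
coherent sheaf on $X^n$ with an equivariant integrable connection, whose only
singularities are logarithmic poles along $z_i=z_j$ and $z_i=0$. The residues
at the generic points of these divisors are required to be
$c(\sigma_{ij}-1/N)$ and $-d/N$ respectively.
\end{definition}

The {\em monodromy} of such a connection is taken on the space of unordered
$n$-tuples of distinct points of $X\smallsetminus\{0\}$.

\section{Integrals over matrices of theta functions}
\label{sec:integrals}

Let $J_k$ be the upper triangular nilpotent Jordan block of size $k$.
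Atiyah's bundle $I_k$ has as sections the column vectors with $h(x+1)=h(x)$
and $h(x+\tau)=\exp(J_k)h(x)$. It is indecomposable and contains the flag
$\calO_X=I_1\subset I_2\subset\dots\subset I_k$.

Choose unitary matrices $A,B$ of size $N/\delta$ with
\[
 AB=\ee(-n/N)BA,\qquad(\det A)^\delta=(\det B)^\delta=(-1)^n .
\]
There are $\delta^2$ such pairs up to conjugation. Let $\bar E$ be the stable
bundle whose sections satisfy
\begin{equation}
 v(x+1)=Av(x),\qquad
 v(x+\tau)=\ee\bigl(-\tfrac nN(x+\tfrac\tau2)\bigr)Bv(x),
 \label{frame}
\end{equation}
and put $E=\bar E\otimes I_\delta$. These $\delta^2$ bundles $E$ are exactly
the indecomposable bundles of rank $N$ with determinant $\calL$ \cite{At}.
The surjection $I_\delta\to\calO_X$ gives a map $E\to\bar E$, written
$v\mapsto\bar v$.

The vector space $\Hom(I_N,E)$ has dimension $nN$. It consists of the entire
$N\times N$ matrices $\varphi$ with
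\[
 \begin{aligned}
 \varphi(x+1)&=(A\otimes1)\,\varphi(x),\\
 \varphi(x+\tau)&=\ee\bigl(-\tfrac nN(x+\tfrac\tau2)\bigr)
 (B\otimes\exp J_\delta)\,\varphi(x)\exp(-J_N).
 \end{aligned}
\]
We denote the columns by $\varphi_1,\dots,\varphi_N$. Thus
$\varphi_1\in H^0(E)$ and $\det\varphi\in H^0(\calL)$. Fix a non-trivial line
bundle $\calP_0$ of degree zero and define the {\em resultant}
\[
 R(\varphi)=\det\Bigl(H^0(E\otimes\calP_0)\to H^0(\calL\otimes\calP_0),\quad
 \xi\mapsto\det(\varphi_1,\dots,\varphi_{N-1},\xi)\Bigr).
\]
This is an $n\times n$ determinant, homogeneous of degree $n(N-1)$ in
$\varphi$. Let $U$ be the product of the groups of unipotent automorphisms
of $I_N$ and of $E$. It has dimension $N+\delta-2$ and preserves
$\det\varphi$, $R(\varphi)$ and $\bar\varphi_1$.

\begin{lemma}
\label{lem:R}
We have $R(\varphi)\neq0$ if and only if $\varphi$ embeds $I_{N-1}$ as a
subbundle. The hypersurface $R=0$ is irreducible. On its complement
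$\det\varphi\not\equiv0$ and $U$ acts freely.
\end{lemma}

\begin{proof}
If $I_{N-1}$ is a subbundle, the quotient is $\calL$. Since
$I_{N-1}\otimes\calP_0$ has no cohomology, $R\neq0$. Otherwise all the
sections $\det(\varphi_1,\dots,\varphi_{N-1},\xi)$ have a common zero, and
$R=0$.

As $n>N$, the semistable bundle $I_N^\vee\otimes E$ is globally generated.
Hence the pairs consisting of a line in a fibre of $I_{N-1}$ and a map
$\varphi$ which kills it form a vector bundle over ${\mathbb P}(I_{N-1})$. Its
total space is irreducible of dimension $nN-1$ and maps onto $\{R=0\}$.

Let $R(\varphi)\neq0$. If $\det\varphi\equiv0$, then $\varphi$ gives a
retraction of $I_N$ onto $I_{N-1}$, which is impossible. An element of $U$
fixing $\varphi$ gives a unipotent automorphism $a$ of $E$ preserving
$I_{N-1}$. It is trivial on the quotient line bundle, so that
$a-1\in\Hom(E,I_{N-1})=0$. As $\varphi$ is injective, the element is trivial.
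\end{proof}

For $z\in\C^n$ with $\sum z_i=0$, define an affine variety and a multivalued
function on it by
\begin{equation}
 \begin{aligned}
 Y_E(z)&=\{\varphi\in\Hom(I_N,E)\mid\det\varphi=\Theta_z,\ R(\varphi)\neq0\},\\
 \Phi&=\Delta(z)^{c(N-1)/N}R(\varphi)^{-c}.
 \end{aligned}
 \label{def:Y}
\end{equation}
Outside a proper algebraic set of divisors $\sum[z_i]$, the map $\det$ is a
submersion along $Y_E(z)$ and these varieties form a locally trivial
fibration, for all $E$. We call such $z$ {\em generic}.

Let $d\varphi$ and $ds$ be constant volume forms on $\Hom(I_N,E)$ and
$H^0(\calL)$. Let $\omega$ be the contraction of the form $d\varphi/ds$ on
$Y_E(z)$ with a basis of the Lie algebra of $U$. It is the pull-back of a
volume form on $Y_E(z)/U$, and its degree is
\[
 m=(n-1)(N-1)-\delta+1 .
\]
We write $H_m(Y_E(z),\Phi)$ for the homology of compact cycles with
coefficients in the branches of $\Phi$.

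\begin{theorem}
\label{thm:main}
Let $\kappa$ be irrational and consider \eqref{KZ} with values in
$(\C^N)^{\otimes n}$, over the generic points of the hyperplane $\sum z_i=0$.

(i) Let $d=1$. For every $E$ and every horizontal family of cycles
$\Gamma\in H_m(Y_E(z),\Phi)$, each component of the vector
\begin{equation}
 F_\Gamma(z,x)=\int_\Gamma\Phi\,\bar\varphi_1(x)\,\omega
 \label{period}
\end{equation}
equals $\langle w(z_1-x)\otimes\dots\otimes w(z_n-x),\Psi(z)\rangle$ for a
unique solution $\Psi$ of \eqref{KZ}. The solutions so obtained span the whole
$N^n$-dimensional space of solutions.

(ii) For any $d$, the local system of solutions is a direct summand of a
finite direct sum of the local systems $H_m(Y_E(z),\Phi)$. On each term the
projection has the form $\Gamma\mapsto\int_\Gamma\Phi\,\Omega$, where $\Omega$
is a $(\C^N)^{\otimes n}$-valued algebraic $m$-form on $Y_E(z)$, meromorphic
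in $z$.
\end{theorem}

Part (i) is a formula for $\Psi$ itself. By translation invariance it gives
the function $F(z)=\langle w(z_1)\otimes\dots\otimes w(z_n),\Psi(z)\rangle$
of $n$ independent variables. Define covectors $W_\alpha$ for multi-indices
$\alpha$ by
\[
 W_0=w(z_1)\otimes\dots\otimes w(z_n),\qquad
 W_{\alpha+1_i}=\partial_iW_\alpha+c\sum_{j\neq i}W_\alpha\,r_{ij}(z_i-z_j).
\]
Then
\begin{equation}
 \langle W_\alpha,\Psi\rangle=\partial^\alpha F.
 \label{inversion}
\end{equation}
For irrational $c$ the $W_\alpha$ span the dual of $(\C^N)^{\otimes n}$ at a
general point, by the irreducibility in Theorem~\ref{thm:rigid} below. Hence
Cramer's rule solves \eqref{inversion} for $\Psi$. For all but finitely many
$c$ the indices $0\leqq\alpha_i<N$ suffice. Indeed, their determinant is a
polynomial in $c$, whose value at $c=0$ is a product of Wronskians of $w$.

\section{Rigidity of the KZ connection}
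\label{sec:rigidity}

Etingof \cite{Et1} showed that the monodromy of \eqref{KZ} is a module over
the double affine Hecke algebra. For generic parameters it is an irreducible
``perfect'' module; see \cite{Ch2,CEE}. We need a uniqueness statement at
every irrational level. We prove it by the method of intertwiners
\cite{Ch2,SuV}.

\begin{theorem}
\label{thm:rigid}
Let $c$ be irrational. The monodromy of $\K$ is irreducible. If $\calV$ is a
connection of KZ type with irreducible monodromy, there are a flat line
bundle $\calP$ on $X$ and an equivariant horizontal map
$\calV\to\K\otimes\calP^{\boxtimes n}$ which is an isomorphism outside
codimension two.
\end{theorem}

\begin{proof}
Place the $n$ points at increasing heights in the direction of $\tau$. The
braid group of $X\smallsetminus\{0\}$ is generated by the half twists $b_i$,
the loops $x_i$ of the $i$-th point along the period $1$, and the braid $\pi$
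which moves each point to the place of the next one, the last point crossing
the period $\tau$. Conjugation by $\pi$ defines $b_i$ and $x_i$ for all
$i\in\Z$.

For a connection of KZ type, a loop of one point around $0$ acts by a
primitive $N$-th root of unity, and $b_i$ is semisimple with eigenvalues among
$\pm\ee(c(\pm1-1/N)/2)$. Put
\[
 p=\ee(c/N),\qquad t=p^N,\qquad\sT_i=p^{1/2}b_i,\qquad\sX_i=p^ix_i .
\]
With a suitable orientation of the $x_i$ we obtain the relations of the
double affine Hecke algebra \cite{Ch2}. Namely, the $\sT_i=\sT_{i+n}$ satisfy
the affine braid relations, the $\sX_i$ commute, $\sT_i$ commutes with $\sX_j$
for $j\not\equiv i,i+1\pmod n$, and
\begin{gather*}
 (\sT_i-t^{1/2})(\sT_i+t^{-1/2})=0,\qquad
 \sT_i\sX_i\sT_i=\sX_{i+1},\qquad\sX_{i+n}=q\sX_i,\\
 \pi\sT_i\pi^{-1}=\sT_{i+1},\qquad\pi\sX_i\pi^{-1}=p^{-1}\sX_{i+1}.
\end{gather*}
Here $q=\zeta p^n$, where $\zeta=\eps^{\pm d}$ according to the orientation.
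Tensoring with $\calP^{\boxtimes n}$ multiplies the $\sX_i$ and $\pi$ by two
arbitrary non-zero constants. We call this {\em rescaling}. We shall show that
an irreducible finite dimensional module is unique up to rescaling and has
dimension $N^n$.

Let $G\subset\C^\times$ be generated by $q$ and $t$. Since $p$ is not a root of
unity, we have
\begin{equation}
 q^N=t^n,\qquad|G/\langle t\rangle|=N,\qquad|G/\langle q\rangle|=n,\qquad
 p^k\in G\iff N\mid k.
 \label{G}
\end{equation}
A weight of a module is a joint eigenvalue $a=(a_i)_{i\in\Z}$ of the $\sX_i$,
so that $a_{i+n}=qa_i$. The group of permutations $g$ of $\Z$ with
$g(i+n)=g(i)+n$ acts on such sequences by
\[
 (ga)_i=p^{\deg g}a_{g^{-1}(i)},\qquad
 \deg g=\frac1n\sum_{i=1}^n(g(i)-i).
\]
The intertwiners $\sS_i=\sT_i\sX_i-\sX_i\sT_i$ satisfy the braid relations and
exchange $\sX_i$ with $\sX_{i+1}$. Moreover,
\[
 \sS_i=\sT_i(\sX_i-\sX_{i+1})+(t^{1/2}-t^{-1/2})\sX_{i+1},
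\]
and $\sS_i^2$ is a non-zero multiple of
$(\sX_i-t\sX_{i+1})(\sX_{i+1}-t\sX_i)$. Reduced words in the $\sS_i$ and
$\pi^{\pm1}$ define operators $\sS_g$ which send weight $a$ to weight $ga$.

Call a sequence $a$ {\em standard} if it is a bijection from $\Z$ onto a coset
of $G$ and $a_j=ta_i$ implies $j>i$.

\begin{lemma}
Every weight of a finite dimensional module is standard.
\end{lemma}

\begin{proof}
Suppose that for some $i$ there is no $j>i$ with $a_j=t^{\pm1}a_i$. Then
invertible intertwiners move the entry $a_i$ arbitrarily far to the right.
As $q$ is not a root of unity, this produces infinitely many weights, which
is impossible.

Hence any index $i_0$ starts a chain $i_0<i_1<\cdots$ with
$a_{i_k}=t^{l_k}a_{i_0}$ and $l_{k+1}=l_k\pm1$. Each value occurs at most $n$
times in $a$, so the $l_k$ are unbounded and cover $n$ consecutive integers.
By \eqref{G}, $a_1,\dots,a_n$ represent all $n$ classes of
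$a_{i_0}G/\langle q\rangle$. Thus $a$ is a bijection onto $a_{i_0}G$. The $l_k$
are then distinct, so $l_k=k$ for all $k$ or $l_k=-k$ for all $k$. The second
case would give $i_n=i_0-nN$. Hence $a_{i_1}=ta_{i_0}$.
\end{proof}

Let $a$ be a weight. If $ga$ is standard, then $g$ preserves the order of each
pair $i,j$ with $a_j=ta_i$. A reduced word for $g$ never exchanges such a
pair, so $\sS_g$ is an isomorphism of weight spaces. Every standard sequence
is proportional to some $ga$, and therefore to a weight.

Define $u$ by $a_{u(i)}=ta_i$. Taking the product over $i=1,\dots,n$ gives
$q^{\deg u}=t^n$. Hence $\deg u=N$ and $ua=a$. By \eqref{G} and the injectivity
of $a$, the element $u$ generates the stabiliser of $a$.

Let $v$ be a vector of weight $a$ which is also an eigenvector of $\sS_u$. The
span of the $\sS_gv$ is stable under $\sX_i$, $\pi^{\pm1}$ and $\sS_i$. It is
stable under $\sT_i$ as well, since adjacent entries of a weight are
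distinct. Each $\sS_{u^k}v$ is a multiple of $v$. Indeed, a product of
intertwiners acts on a weight vector as a multiple of the intertwiner of the
product, and the $\sS_{u^k}$ are invertible on the weight space. Thus {\em in
the submodule generated by $v$ the weight $a$ has multiplicity one}.

Let $M$ and $M'$ be irreducible. After rescaling they contain such vectors
$v$ and $v'$, with the same weight and the same eigenvalue of $\sS_u$. The
submodule of $M\oplus M'$ generated by $(v,v')$ is proper by what we have just
shown. It is therefore the graph of an isomorphism.

The dimension of $M$ is the number of cosets $g\langle u\rangle$ with $ga$
standard. Assume that $a$ takes values in $G$. Then $g\mapsto a\circ g^{-1}$
identifies these cosets with the standard bijections $\Z\to G$ modulo powers
of $t$. Such a class is determined by its reduction
$\bar a:\Z\to G/\langle t\rangle$, and each of the $N^n$ maps with
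$\bar a_{i+n}=q\bar a_i$ occurs: one writes the successive powers of $t$ at
the successive places where $\bar a_i=1$. Hence $\dim M=N^n$. In particular
the monodromy of $\K$ is irreducible.

We have obtained an isomorphism between $\calV$ and
$\K\otimes\calP^{\boxtimes n}$ off the polar divisors. Along each divisor, no
two of the possible eigenvalues of the residue differ by a non-zero integer.
So the isomorphism extends across its generic points. By Hartogs' theorem it
extends to a map on $X^n$, which is algebraic since $X^n$ is projective.
\end{proof}

\section{Integral representation (1)}
\label{sec:int1}

In this section we prove Theorem~\ref{thm:main}. Throughout, $c$ is
irrational. We construct a connection of KZ type whose solutions are by
construction the integrals of \S\ref{sec:integrals}, and apply
Theorem~\ref{thm:rigid}.

For $0\leqq j\leqq N$ let $\Coh_j$ be the smooth stack of coherent sheaves $\F$
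on $X$ of rank $j$ and degree $n$ with $\Hom(\F,\calO_X)=0$. Let $\VV_j$ be the
vector bundle of rank $n$ over it with fibre $H^0(\F)$. The dual bundle
$\VV_j^\vee$ has fibre $\Ext^1(\F,\calO_X)$. The pairing takes values in
$H^1(\calO_X)$, which we identify with $\C$ so that $I_2$ has class $1$. Let
$\VV_j^\circ\subset\VV_j$ be the open part where $v:\calO_X\to\F$ is injective.
Passing to the cokernel gives the basic isomorphism of \cite{La},
\begin{equation}
 \VV_{j+1}^\circ\cong\VV_j^\vee\smallsetminus0 .
 \label{DL}
\end{equation}
The open part of $\VV_1^\circ$ where $\F$ is a line bundle is $X^{(n)}$.

The line bundles
\[
 \lambda=\det H^0(\F),\qquad\mu=\det H^0(\det\F),\qquad\nu=(\det\F)|_0
\]
are preserved by \eqref{DL}. We consider the formal powers
\begin{equation}
 \T_j=\lambda^{j-c}\otimes\mu^{c/N-1}\otimes\nu^{d/N}.
 \label{twist}
\end{equation}
A {\em $\T_j$-module} is a holonomic left module over the algebraic
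differential operators on $\T_j$, defined by descent from smooth charts. We
write $H^0$ for the global sections of the underlying quasi-coherent sheaf.
Infinitesimal automorphisms of points act on a $\T_j$-module through their
character on $\T_j$. The group $\C^\times$ which scales a direct summand of $\F$
of rank $l$ and degree $k$ has weight
\begin{equation}
 c\Bigl(\frac{nl}N-k\Bigr)+\frac{dl}N\pmod\Z
 \label{weight}
\end{equation}
on each $\T_j$. For $0\leqq l\leqq N$ this is an integer only if $(l,k)=(0,0)$
or $(N,n)$.

Call a point {\em bad} if it has a one-parameter group of automorphisms of
non-integral weight. By \eqref{weight} the following points are bad:
\begin{enumerate}
\item[(a)] the decomposable sheaves in $\Coh_N$;
\item[(b)] the points of the zero section of $\VV_j^\vee$, for $0\leqq j<N$;
\item[(c)] the points of $\VV_j\smallsetminus\VV_j^\circ$, for $0<j<N$. Here $v$
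 lies in the torsion of $\F$, and we scale a complement of the torsion.
\end{enumerate}

\begin{lemma}
\label{lem:clean}
Restriction to the complement of a closed substack of bad points is an
equivalence on twisted modules. Its inverse is the direct image, which has no
higher cohomology. In particular, it preserves simplicity and global sections.
\end{lemma}

\begin{proof}
A derived fibre at a bad point is a complex of representations of $\C^\times$
of non-integral weight, so it vanishes. Hence no non-zero holonomic complex is
supported on the closed substack. Apply this to the local cohomology complex
of a module and to the higher direct images.
\end{proof}

\subsection*{The cuspidal module}

An indecomposable sheaf in $\Coh_N$ is a semistable bundle. A Fourier-Mukai
transform identifies the stack of semistable bundles of rank $N$ and degree
$n$ with that of torsion sheaves of length $\delta$ \cite{At,Po}. Let $\Reg$ be
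the open substack corresponding to structure sheaves of divisors. It is a
gerbe over $X^{(\delta)}$, and the algebras $\End\F$ form a vector bundle of
rank $\delta$ on it. The indecomposable bundles form the smooth closed
substack $\At\subset\Reg$ lying over the small diagonal. On $\At$ the universal
bundle $\F$ has a stable quotient $\bar\F$.

The map $X\to\At$, $x\mapsto t_x^*E$, induces an isogeny onto the small
diagonal. It pulls $\bar\F|_0$ back to $\bar E$ and $\nu$ back to $\calL$. In
the frame \eqref{frame}, $d/dx$ is a connection on $\bar E$ twisted by
$\calL^{1/N}$. Since $\bar E$ is simple, it is the only one which induces the
trivial connection on $(\det\bar E)^\delta\otimes\calL^{-1}=\calO_X$. It
descends to a connection on $\bar\F|_0$ twisted by $\nu^{1/N}$. Indeed,
automorphisms act on $\bar\F|_0$ by the required character, the obstruction to
the existence of a connection can be tested after an isogeny, and on both
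sides connections differ by constant $1$-forms. By its characterisation the
connection does not depend on $E$.

As $A$ and $B$ are unitary, $S^d(\bar\F|_0)$ is a direct sum of irreducible
twisted connections. Choose a summand $\calB$ in which the tautological map
$v\mapsto\bar v(0)^d$, $v\in H^0(\F)$, has a non-zero component $f_N$. For
$d=1$ we have $\calB=\bar\F|_0$.

We have $\T_N=(\lambda^N\mu^{-1})^{1-c/N}\otimes\nu^{d/N}$. The line bundle
$\lambda^N\mu^{-1}$ on $\At$ and the determinant ${\mathcal N}$ of the normal
bundle of $\At$ are equivariant under translations, and automorphisms act
trivially on them. Hence translations define connections on both. This makes
$\calB\otimes{\mathcal N}^{-1}$ a $\T_N$-module on $\At$.

Let $\calC$ be its direct image to $\Coh_N$. By Kashiwara's theorem, (a) and
Lemma~\ref{lem:clean}, the derived direct image is a single simple module. On
$\Reg$, the subsheaf of $\calC$ killed by the ideal of $\At$ is $\calB$. Let
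$\M_N$ be the pull-back of $\calC$ to $\VV_N^\circ$. It is a simple
$\T_N$-module, and $f_N$ is a non-zero global section of it.

\begin{lemma}
\label{lem:finite}
The space $H^0(\M_N\otimes\nu^k)$ is finite dimensional for every $k\in\Z$.
\end{lemma}

\begin{proof}
We may compute over $\Reg$, where $\VV_N^\circ=\VV_N\smallsetminus0$. Since
$n\geqq2$, sections are polynomial along the fibres. Invariance under scalar
automorphisms fixes their degree to be $d+Nk$. A section is thus a map
${\mathcal W}\to\calC$, where ${\mathcal W}=S^{d+Nk}\VV_N\otimes\nu^{-k}$.

The bundle of Lie algebras $\End\F$ acts on $\calC$ through its character
$\chi$ on $\T_N$. Hence the map factors through the coherent sheaf
\[
 {\mathcal W}'={\mathcal W}\Big/\sum_{a\in\End\F}(a-\chi(a)){\mathcal W}.
\]
If $\F$ is decomposable, a non-trivial idempotent $a$ has integer eigenvalues
on the fibre of ${\mathcal W}$, while $\chi(a)\notin\Z$. So ${\mathcal W}'$ is
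supported on $\At$ and is killed by a fixed power of its ideal. The subsheaf of
$\calC$ killed by this power has a finite filtration by vector bundles on $\At$.
Since $\At$ is a gerbe over a projective curve, the space of maps from
${\mathcal W}$ to this subsheaf is finite dimensional.
\end{proof}

\subsection*{Radon transforms}

The relative canonical bundle of $\VV_j^\vee\to\Coh_j$ is $\lambda$, and
$\T_{j+1}=\T_j\otimes\lambda$. So a section $f$ of a $\T_{j+1}$-module on
$\VV_j^\vee$ can be read as a relative top form $f\,d\eta$ with values in a
$\T_j$-module. The next lemma is a form of the comparison of Radon and Fourier
transforms \cite{Br}.

\begin{lemma}
\label{lem:radon}
Let $0<j<N$ and let $\M$ be a simple $\T_{j+1}$-module on
$\VV_j^\vee\smallsetminus0$. Its top de Rham cohomology along the affine
hyperplanes $\langle\eta,v\rangle=1$ is a simple $\T_j$-module $\M'$ on
$\VV_j^\circ$. The map $f\mapsto[f\,d\eta/d\langle\eta,v\rangle]$ gives
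bijections $H^0(\M\otimes\nu^k)\to H^0(\M'\otimes\nu^k)$.
\end{lemma}

\begin{proof}
Extend $\M$ to $\VV_j^\vee$, apply the Fourier transform along the fibres and
restrict to $\VV_j^\circ$. The Fourier transform only relabels the action of the
Weyl algebra on the same sheaf over $\Coh_j$. By (b), (c) and
Lemma~\ref{lem:clean}, all three steps preserve simplicity and global sections.
They commute with tensoring by $\nu$.

It remains to identify the result with $\M'$. Work on a chart of $\Coh_j$, over
$v\neq0$. Let ${\mathcal G}$ be the top de Rham cohomology of $\M$ along the
fibres of $(v,\eta)\mapsto(v,y)$, where $y=\langle\eta,v\rangle$. The Fourier
transform is ${\mathcal G}/(\partial_y+1){\mathcal G}$, and
$\M'={\mathcal G}/(y-1){\mathcal G}$. Scalar automorphisms of $\F$ act by dilations
of $\eta$. By \eqref{weight}, $y\partial_y$ therefore acts semisimply on
${\mathcal G}$, with eigenvalues in one non-integral class modulo $\Z$. Hence $y$
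and $\partial_y$ are bijections between adjacent eigenspaces, and any one
eigenspace maps isomorphically onto each of the two quotients. We use the
eigenspace which contains the classes of global sections.
\end{proof}

Using \eqref{DL} and applying the lemma $N-1$ times to $\M_N$, we obtain a
simple $\T_1$-module $\M_1$ on $\VV_1^\circ$. It has a non-zero section $f$,
the image of $f_N$, and
\begin{equation}
 \dim H^0(\M_1\otimes\nu^k)<\infty\qquad\text{for all }k.
 \label{finite1}
\end{equation}

On $X^{(n)}$ we have $\lambda=\mu$, so that
\begin{equation}
 \T_1=\lambda^{-c(N-1)/N}\otimes\nu^{d/N}.
 \label{T1}
\end{equation}
Let $s$ be the canonical section of $\calO_X(D)$, $D\in X^{(n)}$. The
discriminant is a section of $\lambda^2$, and $s(0)$ is a section of $\nu$. Away
from their zeros these sections trivialise $\T_1$. We call this the
{\em canonical trivialisation}.

\subsection*{Singularities of the transform}

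\begin{lemma}
\label{lem:type}
In the canonical trivialisation, the pull-back of $\M_1$ to the complement of
the divisors $z_i=z_j$ and $z_i=0$ in $X^n$ extends to a connection $\calV$ of
KZ type with irreducible monodromy. The section $f$ extends to a non-zero
global section of $\calV$.
\end{lemma}

\begin{proof}
Extend $\M_1$ to $\VV_0^\vee$ by (b). By duality, $\VV_0^\vee$ is the stack of
sheaves of length $n$ with a section. The support map sends it to $X^{(n)}$, and
\'etale locally on $X^{(n)}$ it is the quotient of $gl_n\times\C^n$ by $GL_n$.
Let $\calQ$ be the quasi-coherent direct image of $\M_1$ to $X^{(n)}$. It is
obtained locally by taking $GL_n$-invariants. Over a reduced divisor, the
points where the section does not generate the sheaf are bad. So $\calQ$
agrees with $\M_1|_{X^{(n)}}$ off the discriminant.

We use the theorem of Gan and Ginzburg \cite{GG}, extended to curves by
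Finkelberg and Ginzburg \cite[\S3]{FG}. It says that taking radial parts
identifies the Hamiltonian reduction of the twisted differential operators on
this stack with the spherical subalgebra $\se\sH\se$ of Etingof's sheaf $\sH$ of
Cherednik algebras \cite{Et2}. Here $\se$ is the symmetriser of $S_n$. In a local
trivialisation of \eqref{T1}, $\sH$ is generated by $\calO_{X^n}$, $S_n$ and
Dunkl operators, which up to regular terms are
\begin{equation}
 D_i=\partial_i+c\sum_{j\neq i}\frac1{z_i-z_j}(1-\sigma_{ij}).
 \label{Dunkl}
\end{equation}
To check the parameter, note that the only factor of $\T_1$ not pulled back
from $X^{(n)}$ is $\lambda^{1-c}$. Invariant sections on $gl_n\times\C^n$
therefore have the form $\det(v,av,\dots,a^{n-1}v)^{c-1}h(a)$. The Laplacian in
$a$ acts on the class function $h$ as
\[
 \sum_i\partial_i^2+2c\sum_{i<j}\frac{\partial_i-\partial_j}{z_i-z_j},
\]
which is $\sum D_i^2$ on symmetric functions. Since $GL_n$ is reductive,
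$\calQ$ is a locally finitely generated $\se\sH\se$-module.

{\em The sheaf $\calQ$ is $\calO$-coherent.} Choose a good filtration on
$\calQ$. The algebra $\gr\se\sH\se$ consists of the functions on
$T^*X^n/S_n=(X^n\times\C^n)/S_n$ \cite{Et2}, so $\gr\calQ$ is a coherent sheaf
on this variety. The variety is projective over $\C^n/S_n$. The bundle $\nu$ is
relatively ample, because its pull-back to $X^n$ is
$\calO_X([0])^{\boxtimes n}$. For large $k$, the sheaf $\gr\calQ\otimes\nu^k$ is
therefore globally generated and has no higher cohomology. The latter
property implies
\[
 H^0(\gr\calQ\otimes\nu^k)=\gr H^0(\calQ\otimes\nu^k).
\]
By \eqref{finite1} this graded $\C[\C^n]^{S_n}$-module is finite dimensional, so
it is supported at the origin. By global generation, $\gr\calQ$ is supported on
the zero section. This proves the claim.

Put $\calV=\sH\se\otimes_{\se\sH\se}\calQ$, so that $\se\calV=\calQ$. Since
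$\sH\se$ is finite over $\se\sH\se$, the sheaf $\calV$ is generated from $\calQ$
by operators of bounded order. Hence it is coherent on $X^n$. Off the diagonals
it is the pull-back of $\calQ$, and so it is a vector bundle with a twisted
connection.

{\em The sheaf $\calV$ is torsion free.} Its torsion is an $\sH$-submodule
supported on the diagonals. Suppose that it is not zero, and take a point of
its support with minimal stabiliser $S'\neq1$. Near this point the support lies
in the fixed locus of $S'$. The completed stalk is a module over the rational
Cherednik algebra of $(S',\C^n)$ \cite{Et2,BE}. Dividing by the coordinates
along the fixed locus, we obtain a non-zero finite dimensional module over the
rational Cherednik algebra of the reflection representation of a factor $S_l$
of $S'$, with $l\geqq2$. In this algebra the sum of the commutators of Dunkl
operators with the dual coordinates is $l-1+2c\sum_{i<j}\sigma_{ij}$. Its trace
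must vanish, which contradicts the irrationality of $c$.

Thus $f\in H^0(\calQ)$ is non-zero at the generic point. By \eqref{Dunkl} the
twisted connection has residue $c(\sigma_{ij}-1)$ along $z_i=z_j$. The canonical
trivialisation adds $c(N-1)/N$ to it and creates the residue $-d/N$ along
$z_i=0$. So $\calV$ is of KZ type. In particular it has regular singularities,
and its monodromy is irreducible because $\M_1$ is simple.
\end{proof}

\subsection*{Periods}

We write a point of $X^n$ locally as $(z_1-x,\dots,z_n-x)$ with $\sum z_i=0$.

\begin{lemma}
\label{lem:period}
Over a dense Zariski open set, $\calV$ is a direct summand of a finite sum of
the Gauss-Manin connections dual to $H_m(Y_E(z),\Phi)$, up to the factor
$\Theta_z(x)^{-d/N}$. If $d=1$, the values on $f$ of the solutions of $\calV$
are the linear combinations of the components of
$\Theta_z(x)^{-1/N}F_\Gamma(z,x)$.
\end{lemma}

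\begin{proof}
Compose the $N-1$ transforms of Lemma~\ref{lem:radon}. We find that $\M_1$ is
the top relative de Rham cohomology of a tower of affine bundles
$Z\to\VV_1^\circ$. The coefficients are the pull-back of $\calC$ under a smooth
map $Z\to\Coh_N$. A point of $Z$ is a sheaf $\F\in\Coh_N$ with a flag of $N$
subsheaves, whose successive quotients are identified with $\calO_X$, and whose
adjacent extension classes are all equal to $1$. Such a flag is isomorphic to
that of $I_N$, uniquely up to a unipotent automorphism of $I_N$.

Since $\calC$ is a direct image from $\At$, only indecomposable $\F$ contribute.
After translation by $x$, Lemma~\ref{lem:R} shows that the corresponding part of
the fibre of $Z$ over $\sum[z_i-x]$ is
\[
 \coprod_EY_E(z)/(U\times C_N),
\]
where $C_N$ is the group of $N$-th roots of unity acting by scalars. It has
dimension $m$. By generic base change, the fibre of $\calV$ is its $m$-th de Rham
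cohomology with coefficients in the induced connection. Division by $U$ does
not change the cohomology, and division by $C_N$ picks out a direct summand.

We now compute the coefficients and the form representing $f$. At the top of
the tower, trivialise $\lambda,\mu,\nu$ by bases of $H^0(E)$ and $H^0(\calL)$
and by the frame of $\calL$ at $x$. At the bottom, use $\calL$ in the same way.
Let $b$ be a horizontal covector of $\calB$; it is constant in the frame
\eqref{frame}. The ratios of the two sets of trivialisations and the volume
forms of Lemma~\ref{lem:radon} are invariant under translations and vanish
nowhere. Hence the integrand is
\[
 \langle b,\bar\varphi_1(x)^d\rangle\,h(\varphi)\,\omega ,
\]
where $h$ is a product of complex powers of invertible regular functions on
$\{R\neq0\}\subset\Hom(I_N,E)$. The branches of $h$ form the local system of
coefficients. As $R=0$ is irreducible, $h$ is a constant multiple of
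$R^\alpha$ for some $\alpha\in\C$.

The exponent is fixed by invariance under scalar automorphisms. By
\eqref{T1}, in the present trivialisation the integrand must have degree
$-cn(N-1)/N+d/N$ in $s=\det\varphi$, that is, degree $-cn(N-1)+d$ in $\varphi$.
The form $\omega$ has degree zero and $R$ has degree $n(N-1)$. Therefore
$\alpha=-c$.

Passing to the canonical trivialisation multiplies the integral by
$\Theta_z(x)^{-d/N}$ and by the power $c(N-1)/2N$ of the discriminant of
$\Theta_z$. The discriminant is homogeneous of degree $2n$ on $H^0(\calL)$. Its
value at $\Theta_z$ is a constant multiple of $\Delta(z)^2$, since the two have
the same zeros and the same quasi-periodicity on $\sum z_i=0$. This gives the
function $\Phi$ of \eqref{def:Y}. Finally, the coefficients have regular
singularities, so the de Rham cohomology is dual to the twisted homology.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}

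By Lemma~\ref{lem:type} and Theorem~\ref{thm:rigid}, there is a map
\begin{equation}
 \calV\to\K\otimes\calP^{\boxtimes n}
 \label{iso}
\end{equation}
which is an isomorphism outside codimension two. On $\sum z_i=0$ the flat bundle
$\calP^{\boxtimes n}$ is trivial. Comparing \eqref{solK} with
Lemma~\ref{lem:period}, we obtain the direct summand in (ii). The splitting
extends to all generic $z$, because both sides are local systems there. As
$Y_E(z)$ is affine, the classes corresponding to the coordinate covectors of
$(\C^N)^{\otimes n}$ are represented by algebraic forms. These are the
components of $\Omega$. This proves (ii).

Let $d=1$. We must remove $\calP$ from \eqref{iso}. Observe that
$\K\otimes\calP^{\boxtimes n}\cong\K$ if and only if the flat bundle $\calP^N$
is trivial. Indeed, the matrices $\beta$ and $\gamma$ give the isomorphisms when
$\calP^N$ is trivial. Conversely, restriction to one factor of $X^n$ gives
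$\calE\otimes\calP\cong\calE$, so the underlying bundle of $\calP$ has order
dividing $N$. We may then assume that it is trivial. Since the bundle $\K$ is
simple, the connection form of $\calP$ is zero.

Hence the flat bundle $\calP^N$ is determined by \eqref{iso}. For $d=1$ both
$\calV$ and $\K$ are constructed algebraically from the triple $(X,0,c)$. For
$\calV$, the only choice was the identification $H^1(\calO_X)=\C$. It changes the
Fourier transforms by dilations, under which our modules are invariant. For
$\K$, the bundle $\calE$ is the stable bundle of rank $N$ with determinant
$\calO_X([0])$, and $r$ is characterised by its pole. The connection
$\partial-\theta'/N\theta$ on $\calE$ is the one with residue $-1/N$ which
induces the trivial connection on $\calO_X([0])$.

It follows that $\calP^N$ is invariant under $x\mapsto-x$. So its square is
trivial, and it is given by a two-torsion point of $X$. This point is fixed by
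all field automorphisms of $\C$ which fix $c$ and the invariant $j(\tau)$, acting
through a model of $X$ over $\Q(j(\tau))$. Suppose that $j(\tau)$ is
transcendental over $\Q(c)$. Then these automorphisms permute the three points of
order two transitively. Hence $\calP^N$ is trivial, and we may take $\calP$
trivial.

Now \eqref{iso} sends $f$ to a non-zero element of
$H^0(\K)=\C\,w^{\otimes n}$. Evaluate all solutions on this element, using
\eqref{solK} on one side and Lemma~\ref{lem:period} on the other. We find that
the components of the $F_\Gamma$ span exactly the space
\[
 {\mathcal S}_\tau=\{\langle w(z_1-x)\otimes\dots\otimes w(z_n-x),\Psi(z)\rangle
 \mid\Psi\text{ solves }\eqref{KZ}\}.
\]

It remains to treat an arbitrary modulus $\tau_0$. For every $\tau$, both
$\K$ and $\calV$ are irreducible of rank $N^n$. So a solution of either is
determined by its value on a non-zero invariant section. This gives the
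uniqueness of $\Psi$. It also shows that ${\mathcal S}_\tau$ and the span of the
components of the $F_\Gamma$ both have dimension $N^n$. In particular
${\mathcal S}_\tau$ varies continuously with $\tau$.

A cycle $\Gamma$ over a generic $z$ at $\tau_0$ is compact, and $\det$ is a
submersion along it. So it persists for nearby $(z,\tau)$, and $F_\Gamma$ is
holomorphic in $\tau$. Its components lie in ${\mathcal S}_\tau$ for a dense set of
$\tau$, and hence also for $\tau_0$. Equality of dimensions completes the proof
of (i).\qed

\section{Integral representation (2)}
\label{sec:int2}

We now remove the restrictions on the modules and on the level. It suffices to
consider irreducible modules $V_1,\dots,V_L$. Choose embeddings
$V_l\subset(\C^N)^{\otimes n_l}$ with $n_l\geqq1$ and $n=\sum n_l>N$. This is
possible since $\Lambda^N\C^N$ is trivial. The operator
$\sum_{i<j}(\sigma_{ij}-1/N)$ acts on $V_l$ by a rational scalar $h_l$. Put
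$h=\sum h_l$. Split the $n$ variables into $L$ groups and put
\[
 z_{l,i}(y,\rho)=y_l+\rho\,\xi_{l,i},\qquad i=1,\dots,n_l,
\]
with general constants $\xi_{l,i}$.

\begin{theorem}
\label{thm:general}
Let $\kappa$ be irrational. Every solution $\psi$ of \eqref{KZ} with values in
$V_1\otimes\dots\otimes V_L$ has the form
\begin{equation}
 \psi(y)=\frac1{2\pi i}\oint\rho^{-ch}\,\Psi(z(y,\rho))\,\frac{d\rho}\rho
 \label{fusion}
\end{equation}
for general $y$. Here $\Psi$ is a finite sum of the integral solutions of
Theorem~\ref{thm:main}, and the contour is a small circle on which the integrand
is single valued.
\end{theorem}

\begin{proof}
Pull the equations for $(\C^N)^{\otimes n}$ back to the variables $(y,\rho)$.
In the equation for $\partial/\partial y_l$, the terms within the $l$-th group
cancel because $r_{21}(-x)=-r_{12}(x)$. This equation is therefore regular at
$\rho=0$, where it becomes \eqref{KZ} for the modules $(\C^N)^{\otimes n_l}$.

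The equation for $\partial/\partial\rho$ has a simple pole with residue $cK$.
Here $K$ is the sum of the $\sigma_{ij}-1/N$ over the pairs which lie in a
common group. The operator $K$ is diagonalisable and its eigenvalues differ by
integers. So the pole is non-resonant, and the solutions are
\begin{equation}
 \Psi=G(y,\rho)\,\rho^{cK}\psi(y),\qquad G(y,0)=1,
 \label{frobenius}
\end{equation}
where $G$ is holomorphic and $\psi$ is any solution of the limit equations. If
$\psi$ has values in $V_1\otimes\dots\otimes V_L$, then $K\psi=h\psi$, and
\eqref{fusion} is Cauchy's formula. For general $\xi$ and $y$, a small circle
consists of translates of generic points, so Theorem~\ref{thm:main} applies.
\end{proof}

We say that a local system is {\em of geometric origin} if all its irreducible
constituents are so in the sense of \cite[6.2.4]{BBD}. This class contains the
homology of algebraic families. It is stable under pull-backs and nearby
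cycles, and membership can be tested on a finite cover of a dense open set.

\begin{theorem}
\label{thm:rational}
Let $\kappa\neq0$ be rational and let the $V_l$ be finite dimensional.

(i) Let $d=1$. Every solution of \eqref{KZ} is the constant term at $c=1/\kappa$
of a finite sum of the expressions obtained from \eqref{period},
\eqref{inversion} and \eqref{fusion}, with cycles independent of $c$ and
coefficients meromorphic in $c$. Thus it is given by the same integrals with
powers of logarithms inserted.

(ii) For every $d$, the local system of solutions of \eqref{KZ} is of geometric
origin.
\end{theorem}

\begin{proof}
(i) Consider the infinite cyclic cover of $Y_E(z)$ on which $\log R$ is single
valued. Its $m$-th homology is finitely generated over a ring of Laurent
polynomials. It specialises onto $H_m(Y_E(z),\Phi)$ for all but finitely many
values of $\ee(c)$. Hence finitely many fixed cycles give integrals which are
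entire in $c$ and which yield a basis of solutions for general $c$. The solution
of \eqref{inversion} is rational in $c$.

Extend the given solution to an entire family $\psi_c$ by fixing its initial
value. The matrix $G$ in \eqref{frobenius} is meromorphic in $c$, as only
finitely many steps of the Frobenius recursion are resonant near a given $c$. So
the corresponding $\Psi_c$ is meromorphic in $c$. By Cramer's rule, so are its
coefficients in the above basis. Now take the constant term of \eqref{fusion}.

(ii) We use the following remark. Let $M_c$ and $M'_c$ be continuous families of
finite dimensional representations of a group, and suppose that $M_c$ embeds in
$M'_c$ for a dense set of $c$. Then for every $c$ the constituents of $M_c$ occur
in $M'_c$. Indeed, a limit of the images in the Grassmannian is a
subrepresentation with the character of $M_c$.

Consider first $(\C^N)^{\otimes n}$. Normalise $\det\varphi$ to be
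$\Theta_z/\Theta_z(0)$. Then the $Y_E(z)$ form an algebraic family over an open
subset of $\{\sum z_i=0\}\subset X^n$. The function $\Phi$ is the power $c/2N$ of
the invertible regular function
$\operatorname{disc}(\det\varphi)^{N-1}R(\varphi)^{-2N}$, which has degree zero in
$\varphi$. Let $M_c$ be the monodromy of the solutions of $\K$ on this base. Take
the $m$-th homology of the fibres with coefficients in Laurent polynomials in
$\ee(c/2N)$, divide by torsion, and sum sufficiently many copies over all $E$.
Let $M'_c$ be its specialisation at $c$.

By Lemma~\ref{lem:period} and \eqref{iso}, $M_c$ embeds in $M'_c$ for a dense set
of $c$. For every $c$, $M'_c$ is a subquotient of a sum of the
$H_m(Y_E(z),\Phi)$. For rational $c$, these are direct summands of the homology of
finite covers of $Y_E(z)$. The remark and translation invariance prove the
assertion for $(\C^N)^{\otimes n}$.

For general $V_l$, apply the remark again. Now $M_c$ is the monodromy for
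$V_1\otimes\dots\otimes V_L$, and $M'_c$ consists of the nearby cycles along
$\rho=0$ of the system for $(\C^N)^{\otimes n}$. To stay within algebraic geometry
we replace the line $\rho\,\xi$ by an algebraic curve tangent to it. The required
embedding for irrational $c$ is \eqref{frobenius}.
\end{proof}

\section{Example (case of $sl_2$)}
\label{sec:example}

Let $N=2$ and $n=3$. There is one bundle $E$, and it is stable. The wedge product
identifies $\Lambda^2H^0(E)$ with $H^0(\calL)$, and hence $H^0(E)$ with
$H^0(\calL)^*$. The resultant $R(v)$ of $v=\varphi_1$ is the equation of the plane
cubic $X\subset{\mathbb P}^2$. The linear form
$\ell_z(v)=\langle\Theta_z,v\rangle$ is the equation of the line through
$z_1,z_2,z_3$.

The class of the extension $\calO_X\to E\to\calL$ defined by $v$ is proportional
to $v$ and has degree $-2$. Hence it is $v/R(v)$, for a suitable normalisation of
$R$. So $Y_E(z)/U$ is the surface $\ell_z(v)=R(v)\neq0$, a double cover of the
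complement of the cubic and the line. Up to a constant, \eqref{period} becomes
\[
 F_\Gamma(z,x)=\Delta(z)^{c/2}\int_\Gamma
 R(v)^{(c-3)/2}\,\ell_z(v)^{(1-3c)/2}\,v(x)\,dv ,
\]
where $dv$ is the standard homogeneous $2$-form on ${\mathbb P}^2$. The complement
has Euler characteristic $4$ and $v(x)$ has two components. This agrees with the
number $2^3$ of solutions.

The case $N=n=2$ lies outside our standing assumption $n>N$. But the formula still
makes sense there and can be checked by hand. Put $z_1=-z_2=z$ and
$\partial=-(2\pi i)^{-1}d/dx$, and take $\bar E=\calO_X([0])$. Modulo $U$,
\[
 \varphi=\begin{pmatrix}a\,\partial\theta&b\,\theta-a\,\partial^2\theta\\
 a\,\theta&-a\,\partial\theta\end{pmatrix},\qquad
 \det\varphi=a^2\bigl(\theta\,\partial^2\theta-(\partial\theta)^2\bigr)-ab\,\theta^2 .
\]
Here $R$ is proportional to $a^2$, we have $m=0$, and $\omega$ is a constant.
Evaluating $\det\varphi=\Theta_z$ at $x=0$ shows that $a$ is proportional to
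$\theta(z)$. Therefore
\[
 F_\Gamma(z,x)=\text{const}\cdot\theta(2z)^{c/2}\,\theta(z)^{1-2c}\,\theta(x).
\]
On the other hand, comparison of residues shows that
\[
 \Psi=\theta(2z)^{c/2}\theta(z)^{-2c}\,(e_0\otimes e_1-e_1\otimes e_0)
\]
solves \eqref{KZ}. Since $\det(w(z-x),w(-z-x))$ is proportional to
$\theta(z)\theta(x)$, the two sides of \eqref{intro} agree. The other three bundles
$E$ give the other three solutions.

\section{Summary and concluding remarks}
\label{sec:summary}

Theorem~\ref{thm:main} and Theorem~\ref{thm:general} express all solutions of the
elliptic KZ equations at irrational level through periods of $R^{-1/\kappa}$.
Theorem~\ref{thm:rational} extends the representation to rational levels and shows
that the monodromy there is of geometric origin. The link between the integrals and
the equations is the rigidity of the KZ connection, Theorem~\ref{thm:rigid}.

The following questions are left open.
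\begin{itemize}
\item We have worked at a fixed modulus. Etingof's additional equation in $\tau$
 \cite{Et1} calls for a normalisation of $R$ and $\omega$ as functions of $\tau$,
 which we have not determined.
\item For Weyl modules, the factorisation theorem of \cite{Ta} is the weight
 decomposition of $V_1\otimes\dots\otimes V_L$. One would like to find the cycles
 $\Gamma$ which correspond to its summands as $\tau\to i\infty$, and so to match
 individual integrals with Etingof's traces.
\item For $d\neq1$ the variety $Y_E(z)$ and the function $\Phi$ are explicit, but we
 have shown only the existence of the forms $\Omega$. A closed formula for them is
 desirable.
\end{itemize}

\end{document}
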